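\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\setlist[enumerate]{label=\textnormal{(\roman*)}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ev}{\mathsf{e}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\TCD}{\mathsf{TCD}}
\newcommand{\TCDs}{\mathsf{TCD}^{\mathrm{sep}}}
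\newcommand{\TMCP}{\mathsf{TMCP}}
\newcommand{\CP}{\mathsf{C}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Nonbranching and Ricci bounds for Lipschitz spacetimes]{Timelike nonbranching and the equivalence of Ricci curvature bounds for Lipschitz spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a globally hyperbolic spacetime with locally Lipschitz metric and weight, we show that a distributional lower bound on the timelike Ricci curvature is equivalent to the timelike curvature-dimension condition. No nonbranching hypothesis is needed: we prove that either condition prevents maximizing timelike geodesics from branching. This confirms, in Lipschitz regularity, a conjecture of Braun--S\'alamo Candal.

Without a weight, and with dimension parameter equal to the dimension of the manifold, both conditions are also equivalent to the timelike measure contraction property. As an application, Lipschitz metrics which are $C^0$-limits of uniformly globally hyperbolic vacuum metrics obey the strong energy condition in the sense of distributions.
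\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article has two aims. The first is to show that, in a Lipschitz spacetime whose timelike Ricci curvature is bounded from below, maximizing timelike geodesics do not branch. The second is to show that the analytic and the synthetic meaning of such a bound coincide. The first result is used for both implications of the second. It rests on an obstacle problem, which replaces the second order geodesic equation by a first order equation with a uniqueness theorem.

\subsection{Background}
Impulsive gravitational waves and thin shells are described by Lorentzian metrics which are only locally Lipschitz. Such metrics have a good causality theory \cite{CG,Sa}, and their maximizers are $C^{1,1}$ \cite{LLS}, but they have no exponential map. An energy condition can be imposed on them in two ways. One can require an inequality for the distribution $\Ric_g$, as in the Hawking theorem of Calisti et al.~\cite{CGHKS}. Or one can require convexity of an entropy along optimal transports. This leads to the timelike curvature-dimension condition $\TCD$ and the weaker timelike measure contraction property $\TMCP$ of Cavalletti--Mondino \cite{CM}, which we use in the form given by Braun \cite{Br}.

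For smooth metrics, the two approaches agree by McCann \cite{Mc} and Mondino--Suhr \cite{MS}. Braun--Calisti \cite{BC} passed from analytic to synthetic bounds for $C^1$ metrics. The closest work to ours is by Braun--S\'alamo Candal \cite{BSC}. Their main theorem derives $\TMCP$ from a distributional bound on any globally hyperbolic Lipschitz spacetime. They also prove the $\TCD$ inequality for measures with chronologically separated supports. They obtain $\TCD$ itself only under a nonbranching hypothesis, which they conjecture to be automatic \cite[Rem.~1.5]{BSC}. Mondino--Ryborz--S\"amann \cite{MRS} verified the entropic $\TCD$ condition for classes of impulsive waves. We are not aware of an earlier implication from synthetic to distributional bounds for Lipschitz or $C^1$ Lorentzian metrics.

\subsection{Timelike nonbranching}
Below, $(M,g,\m)$ is a globally hyperbolic weighted Lipschitz spacetime of dimension $n\geq2$, $K\in\R$, and $N\in[n,\infty)$; see \S\ref{S:prelim} for definitions. We call it \emph{timelike nonbranching} if any two affinely parametrized maximizing timelike geodesics $[0,1]\to M$ which agree on a nondegenerate interval are equal.

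\begin{theorem}[Timelike nonbranching]\label{T:NB}
If $\Ric_{g,\m,N}\geq K$ timelike distributionally, or merely if $\TMCP(K,N)$ holds, then $(M,g)$ is timelike nonbranching.
\end{theorem}

The statement concerns every maximizer, not only almost every one. It cannot be read off from the geodesic equation, whose timelike solutions may branch under the same hypotheses (Example \ref{E:pp}). Its Riemannian model is Deng's theorem for $\mathsf{RCD}$ spaces \cite{De}. In Lorentzian signature, Kunzinger--Reintjes--Steinbauer--Vega-Gonz\'alez \cite{KRSV} have a nonbranching result for $W^{1,p}$ metrics whose full Riemann tensor lies in $L^p$. That hypothesis excludes impulsive waves and shells.

Our proof is local. Near a would-be branching point, the distance from the common past lies below the two functions given by the distances to the two futures. By d'Alembert comparison, these functions are a subsolution and two supersolutions of one uniformly elliptic equation. We place between them a function with log-Lipschitz gradient, and both branches are integral curves of that gradient. The use of ellipticity for Lorentz distance functions comes from Beran et al.~\cite{Oct} and Braun et al.~\cite{BGMOS}. Gigli--Mosconi \cite{GM} used a double obstacle problem to interpolate between Kantorovich potentials. Anderson et al.~\cite{AKKLT} used Osgood's theorem to exclude branching under two-sided Ricci bounds.

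\subsection{Equivalence of analytic and synthetic bounds}

\begin{theorem}[Equivalence]\label{T:main}
For a globally hyperbolic weighted Lipschitz spacetime $(M,g,\m)$, the following are equivalent.
\begin{enumerate}
\item $\Ric_{g,\m,N}\geq K$ timelike distributionally.
\item $\TCD_q(K,N)$ holds for some $q\in(0,1)$.
\item $\TCD_q(K,N)$ holds for every $q\in(0,1)$.
\end{enumerate}
If $\m=\vol_g$ and $N=n$, they are also equivalent to
\begin{enumerate}[resume]
\item $\TMCP(K,n)$ holds.
\end{enumerate}
\end{theorem}

Moreover, the optimal transports in (iii) are unique and induced by maps, and the $\TCD$ inequality holds along almost every geodesic (Theorem \ref{T:path}). The consequences which \cite[Rem.~1.5]{BSC} lists as conditional on nonbranching no longer need that hypothesis. The restriction in (iv) is necessary, since $\TMCP$ is in general weaker than $\TCD$ already for smooth spacetimes \cite[App.~A]{CM}.

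The implication from (i) to (iii) starts from \cite[Prop.~6.2]{BSC}, recalled as Theorem \ref{T:BSC}. The converse implications do not use it. In Riemannian signature, Kunzinger--Oberguggenberger--Vickers \cite{KOV} proved a conditional converse for $C^{1,1}$ metrics, and Mondino--Ryborz \cite{MR} proved the equivalence for metrics in $C^0\cap W^{1,2}_{\mathrm{loc}}$. Like \cite{MR}, we pass through a Bochner inequality and then prescribe the Hessian of the test function pointwise. With no heat flow at hand, we obtain that inequality by comparing a short optimal transport with the flow of a Lipschitz vector field.

\begin{remark}[What remains open]
The Lorentzian statement in the full class $C^0\cap W^{1,2}_{\mathrm{loc}}$ of \cite{MR} is not proved here. We use Lipschitz continuity throughout, most importantly to keep the tangents of maximizers away from the light cone (Lemma \ref{L:geo}).
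\end{remark}

\subsection{Application to limits of spacetimes}
Following \cite{MRS}, smooth globally hyperbolic metrics $g_j$ on $M$ are \emph{uniformly globally hyperbolic} if $\bigcup_j J^+_{g_j}(Y_0)\cap J^-_{g_j}(Y_1)$ is precompact for all compact $Y_0,Y_1\subset M$.

\begin{corollary}[$C^0$-stability]\label{C:stab}
Let $(M,g)$ be a globally hyperbolic Lipschitz spacetime. Let $g_j$ be smooth, uniformly globally hyperbolic metrics which converge to $g$ locally uniformly, with compatible time orientations. If $\Ric_{g_j}(v,v)\geq K\,g_j(v,v)$ for all $j$ and all $g_j$-timelike $v$, then $\Ric_g\geq K$ timelike distributionally.
\end{corollary}

No bound on the derivatives of $g_j$ is assumed. For smooth $g$, this is due to Mondino--Ryborz--S\"amann \cite{MRS}.

\subsection{Organization}
In \S\ref{S:prelim} we fix the setting and derive d'Alembert comparison from measure contraction. Theorem \ref{T:NB} is proved in \S\ref{S:NB}. The two directions of Theorem \ref{T:main} occupy \S\ref{S:forward} and \S\ref{S:converse}. They are assembled in \S\ref{S:end}, where Corollary \ref{C:stab} is also proved.

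\section{Timelike Ricci curvature lower bounds}\label{S:prelim}

\subsection{Geodesics of Lipschitz spacetimes}
Let $M$ be a connected smooth $n$-manifold with a time oriented, locally Lipschitz metric $g$ of signature $+,-,\dots,-$. Causal vectors and curves are future-directed, and $|v|:=\sqrt{g(v,v)}$. We write $\|\cdot\|$ for the Euclidean norm in a chart and fix a smooth background Riemannian metric $r$. The reference measure is $\m=\mathrm e^{-V}\vol_g$, with $V$ locally Lipschitz. We assume global hyperbolicity: causal diamonds are compact, and causal curves in a compact set have bounded $r$-length.

The time separation $l(x,y)$ is the supremum of the lengths of Lipschitz causal curves from $x$ to $y$, with $\sup\emptyset=-\infty$. Put $l_o:=l(o,\cdot)$. We use the following standard facts \cite{CG,Sa}, cf.~\cite[\S2.1]{BSC}. The causal relation $J=\{l\geq0\}$ is closed, and the chronological relation is $I=\{l>0\}$. The function $l_+$ is finite and continuous. Causal emeralds of compact sets are compact, and $M$ is strongly causal. Causally related points are joined by a maximizer.

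By a \emph{geodesic} we always mean a maximizer of positive length, parametrized proportionally to proper time. Geodesics are $C^1$ with everywhere timelike tangent \cite{GL,LLS}. For $S\subset I$, let $G(S)$ be the set of geodesics $\gamma\colon[0,1]\to M$ with $(\gamma_0,\gamma_1)\in S$. Set $\ev_t(\gamma):=\gamma_t$.

\begin{lemma}[First variation]\label{L:geo}
\leavevmode
\begin{enumerate}
\item Geodesics are $C^{1,1}$, and in charts $\|\ddot\gamma\|\leq C\|\dot\gamma\|^2$ with a locally uniform $C$. If $g$ is differentiable at $\gamma_t$ for a.e.~$t$, then the geodesic equation holds for a.e.~$t$.
\item Geodesics in a fixed compact set obey $\max|\dot\gamma|_r\leq C\min|\dot\gamma|_r$. If $S\subset I$ is compact, then $G(S)$ is compact in $C^1$.
\item If $\gamma$ is a geodesic from $x$ to $y$, then in a chart around $y$ and for small $h$,
\begin{equation}\label{E:first}
l(x,y+h)\geq l(x,y)+g(\dot\gamma_1,h)/|\dot\gamma|-C\|h\|^{3/2},
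\end{equation}
locally uniformly in $(x,y)\in I$. Hence $l$ is locally Lipschitz on $I$, and $\nabla l_x(y)=\dot\gamma_1/|\dot\gamma|$ if $l_x$ is differentiable at $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For smooth compactly supported $\xi$ and small $\varepsilon$, the curves $\gamma\pm\varepsilon\xi$ are timelike and not longer than $\gamma$. Since $g_{\gamma\pm\varepsilon\xi}-g_\gamma=O(\varepsilon\|\xi\|)$ and $|\dot\gamma|$ is constant, we get $|\int g(\dot\gamma,\dot\xi)\dd t|\leq C\int\|\xi\|\|\dot\gamma\|^2\dd t$. Thus $g_{ij}(\gamma)\dot\gamma^j$ is Lipschitz, with derivative bounded by $C\|\dot\gamma\|^2$. Under the differentiability assumption, dominated convergence gives the Euler--Lagrange equation.

(ii) By (i), the derivative of $\log|\dot\gamma|_r$ is bounded by $C|\dot\gamma|_r$, whose integral is bounded. Compactness follows from the Arzel\`a--Ascoli theorem and the continuity of $l_+$.

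(iii) Put $\delta:=\|h\|^{1/2}$ and add $(t-1+\delta)h/\delta$ to $\gamma_t$ on $[1-\delta,1]$. By (ii), the new curve is timelike. By (i) and Taylor's formula, the length changes by $g(\dot\gamma_1,h)/|\dot\gamma|+O(\delta\|h\|+\|h\|^2/\delta)$. The remaining claims follow from \eqref{E:first} and its time reversal.
\end{proof}

\subsection{Analytic bounds}
Put $\Ric_\m:=\Ric_g+\Hess V$. In a chart, its components are sums of locally bounded functions and first derivatives of such functions. They can therefore be multiplied by Lipschitz functions and paired with compactly supported Lipschitz densities.

\begin{definition}[Distributional bound, cf.~{\cite[\S2.2]{BSC}}]
We say $\Ric_{g,\m,N}\geq K$ \emph{timelike distributionally} if, for every smooth timelike vector field $X$,
\[
\Ric_\m(X,X)-\frac{\rmd V(X)^2}{N-n}\geq K\,g(X,X)
\]
as distributions. If $N=n$, we require $V$ to be constant and omit the fraction.
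\end{definition}

For a locally Lipschitz vector field $X$, write $\theta:=\dv_\m X=\tr\nabla X-\rmd V(X)$. For compactly supported Lipschitz $\eta$, we have
\begin{equation}\label{E:Boch}
\langle\Ric_\m(X,X),\eta\,\m\rangle=\int\big[\theta\,(X\eta+\theta\eta)-\rmd\eta(\nabla_XX)-\eta\tr(\nabla X)^2\big]\dd\m .
\end{equation}
Here $\tr(\nabla X)^2$ is the trace of the square of the endomorphism $\nabla X$. For smooth data, \eqref{E:Boch} is the integrated form of the identity
\[
\dv_\m\nabla_XX-X\theta=\Ric_\m(X,X)+\tr(\nabla X)^2 .
\]
The general case follows by mollifying $g,V,X,\eta$. Indeed, both sides of \eqref{E:Boch} involve only first derivatives, and these converge boundedly a.e.

\subsection{Synthetic bounds}
All probability measures on $M$ will be compactly supported. Fix $q\in(0,1)$, let $q'<0$ be its conjugate exponent, and set $l^q:=-\infty$ outside $J$.

A coupling of $\mu_0$ and $\mu_1$ is \emph{optimal} if it is concentrated on $J$ and maximizes $\int l^q$. The maximum is denoted by $\ell_q(\mu_0,\mu_1)^q$. Optimal couplings exist as soon as some coupling is concentrated on $J$. Each is concentrated on a $\sigma$-compact set $S\subset J$ which is \emph{cyclically monotone} \cite[Thm.~3.2]{AP}. This means $\sum_i l^q(x_i,y_i)\geq\sum_i l^q(x_i,y_{i+1})$ for all finite cycles of pairs $(x_i,y_i)\in S$.

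The pair $(\mu_0,\mu_1)$ is \emph{timelike $q$-dualizable} if some optimal coupling is concentrated on $I$. It is \emph{separated} if $\spt\mu_0\times\spt\mu_1\subset I$. An \emph{optimal dynamical coupling} is a probability measure $\bpi$ on $G(I)$ such that $(\ev_0,\ev_1)_\sharp\bpi$ is optimal. Then $\mu_t:=(\ev_t)_\sharp\bpi$ is a \emph{$q$-geodesic}, that is, $\ell_q(\mu_s,\mu_t)=(t-s)\ell_q(\mu_0,\mu_1)>0$ for $s<t$. Conversely, every $q$-geodesic with separated endpoints arises in this way; see \cite[Prop.~2.67]{BM} and \cite[Lem.~3.18]{BSC}.

Let $\kappa:=K/(N-1)$. Let $\sin_\kappa$ solve $u''+\kappa u=0$ with $u(0)=0$ and $u'(0)=1$, and let $\pi_\kappa\in(0,\infty]$ be its first positive zero. Set
\[
\tau^{(t)}_{K,N}(L):=t^{1/N}\Big[\frac{\sin_\kappa(tL)}{\sin_\kappa(L)}\Big]^{1-1/N}\quad\text{for }0<L<\pi_\kappa,
\]
and $\tau^{(t)}_{K,N}(L):=\infty$ for $L\geq\pi_\kappa$, $t>0$. These coefficients are nondecreasing in $K$. If $\rho\,\m$ is the absolutely continuous part of $\mu$, let $\mathscr S_N(\mu):=-\int\rho^{1-1/N}\dd\m$.

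\begin{definition}[$\TCD$ and $\TMCP$, cf.~{\cite[Defs.~3.23, 3.26]{BSC}}]
The condition $\TCD_q(K,N)$ holds if, for every timelike $q$-dualizable pair $\mu_i=\rho_i\m$, there are a $q$-geodesic $(\mu_t)$ and an optimal dynamical coupling $\bpi$ from $\mu_0$ to $\mu_1$ with
\begin{equation}\label{E:TCD}
-\mathscr S_{N'}(\mu_t)\geq\int\Big[\tau^{(1-t)}_{K,N'}(|\dot\gamma|)\,\rho_0(\gamma_0)^{-1/N'}+\tau^{(t)}_{K,N'}(|\dot\gamma|)\,\rho_1(\gamma_1)^{-1/N'}\Big]\dd\bpi(\gamma)
\end{equation}
for all $t\in[0,1]$ and $N'\geq N$. We write $\TCDs_q(K,N)$ if this is required only for separated pairs.

The condition $\TMCP^-(K,N)$ requires the same, for some $q$ and without the term containing $\rho_0$, when $\mu_0=\delta_o$ and $\mu_1=\rho_1\m$ is concentrated on $I^+(o)$. The condition $\TMCP(K,N)$ requires $\TMCP^-(K,N)$ for both time orientations.
\end{definition}

\begin{theorem}[Braun--S\'alamo Candal {\cite[Thm.~6.1, Prop.~6.2]{BSC}}]\label{T:BSC}
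If $\Ric_{g,\m,N}\geq K$ timelike distributionally, then $\TMCP(K,N)$ holds, and $\TCDs_q(K,N)$ holds for every $q\in(0,1)$.
\end{theorem}

\subsection{Contraction of sets and d'Alembert comparison}
We say $\CP^-(K,N)$ holds if
\begin{equation}\label{E:C}
\m[\ev_tG(\{o\}\times A)]\geq\inf_{y\in A}\tau^{(t)}_{K,N}(l_o(y))^N\,\m[A]
\end{equation}
for all $o\in M$, $t\in(0,1)$, and compact $A\subset I^+(o)$ of positive measure. We write $\CP(K,N)$ if this holds for both time orientations. Both properties persist when $K$ is lowered.

\begin{lemma}[Contraction of sets]\label{L:C}
Each of $\TMCP(K,N)$ and $\TCDs_q(K,N)$ implies $\CP(K,N)$.
\end{lemma}

\begin{proof}
If $\mu$ is concentrated on $Z$, Jensen's inequality gives $-\mathscr S_N(\mu)\leq\m[Z]^{1/N}$. Let $\mu_1$ be the normalized restriction of $\m$ to $A$. In the first case, \eqref{E:C} follows at once. In the second case, let $\mu_0$ be uniform on a small closed ball $B_\varepsilon$ around $o$, and drop the first term in \eqref{E:TCD}. As $\varepsilon\to0$, the compact sets $\ev_tG(B_\varepsilon\times A)$ decrease to $\ev_tG(\{o\}\times A)$, which gives \eqref{E:C}. Both hypotheses are invariant under time reversal.
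\end{proof}

Define
\begin{equation}\label{E:Theta}
\Theta(L):=\frac{\rmd}{\rmd t}\Big|_{t=1}\tau^{(t)}_{K,N}(L)^N=N-\frac K3L^2+O(L^4).
\end{equation}
The next inequality appears in \cite{Oct} and \cite[Thm.~6.5]{BSC}. We need it under the sole hypothesis \eqref{E:C}, so we include a proof.

\begin{lemma}[D'Alembert comparison]\label{L:box}
Assume $\CP^-(K,N)$. For $o\in M$ and every nonnegative Lipschitz $\phi$ with compact support in $\{0<l_o<\pi_\kappa\}$,
\begin{equation}\label{E:box}
-\int l_o\,\rmd\phi(\nabla l_o)\dd\m\leq\int\phi\,\Theta(l_o)\dd\m .
\end{equation}
Moreover, the distribution $\dv_\m\nabla l_o$ is locally bounded from above on $I^+(o)$.
\end{lemma}

\begin{proof}
By approximation and arbitrarily fine partitions of unity, it suffices to treat smooth $\phi$ supported in a small coordinate ball $B$, with $\Theta(l_o)$ replaced by $\sup_B\Theta(l_o)$. Put $X:=l_o\nabla l_o$. Let $W\subset I^+(o)$ be a compact neighborhood of $\cl B$ in the chart.

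Let $a>0$, let $\gamma\in G(\{o\}\times\{\phi\geq a\})$, and let $t$ be close to $1$. Then $z:=\gamma_t\in W$. If $l_o$ is differentiable at $z$, Lemma \ref{L:geo} gives $X(z)=t\dot\gamma_t$, and so $\gamma_1=z+(1-t)X(z)+O((1-t)^2)$. Hence
\[
a\leq\phi(\gamma_1)\leq\phi\big(z+(1-t)X(z)\big)+C(1-t)^2=:\phi_t(z),
\]
with $C$ independent of $a$. By \eqref{E:C},
\[
\m[W\cap\{\phi_t\geq a\}]\geq\inf_B\tau^{(t)}_{K,N}(l_o)^N\,\m[\{\phi\geq a\}].
\]
Since $\phi_t\geq0$, integration in $a$ yields
\[
\int\phi\dd\m+(1-t)\int\rmd\phi(X)\dd\m\geq\Big[1-(1-t)\sup_B\Theta(l_o)\Big]\int\phi\dd\m-O((1-t)^2).
\]
Letting $t\to1$ proves \eqref{E:box}. For the last claim, replace $K$ by $\min\{K,0\}$ and $\phi$ by $\phi/l_o$.
\end{proof}

\section{Timelike nonbranching}\label{S:NB}

\subsection{Elliptic considerations}
Let $B\subset\R^n$ be an open ball and let $H(x,p)=T(p)+H_1(x,p)$ on $B\times\R^n$. Here $T$ is a quadratic polynomial. The function $H_1$ is smooth in $p$, and it and each of its $p$-derivatives are bounded and Lipschitz in $x$, uniformly in $p$. We assume $D_p^2H\geq\lambda\,\mathrm{Id}$ for some $\lambda>0$ and put $\cA:=D_pH$. In this subsection, $\dv$ is the Euclidean divergence. A map is \emph{log-Lipschitz} if it has modulus of continuity $Cs(1+|\log s|)$.

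\begin{lemma}[Log-Lipschitz gradient]\label{L:reg}
Let $f\in W^{1,2}(B)$ solve $\dv\cA(x,\rmd f)=b$ with $|b|\leq C_0$. Then $f\in C^1(B)$. On each smaller ball, $\rmd f$ is bounded and log-Lipschitz, with constants depending only on $H$, $C_0$, $\|f\|_{W^{1,2}}$, and the two balls.
\end{lemma}

\begin{proof}
This is a classical Campanato argument. A difference quotient $f^h$ of $f$ in a direction $e$ solves $\dv(a^h\,\rmd f^h)=\dv F^h$, with $a^h$ uniformly elliptic and $F^h$ uniformly bounded. Here we use that $\cA$ is Lipschitz in $x$ and that $b^h=\partial_e\int_0^1b(\cdot+the)\dd t$. By the De Giorgi--Nash theorem \cite[Thm.~8.24]{GT}, $\rmd f$ is locally $C^\alpha$ for some $\alpha>0$.

Suppose $\rmd f$ is locally $C^\alpha$, and let $\beta:=\min\{2\alpha,1\}$. Fix $x_0$, and set $p_0:=\rmd f(x_0)$ and $a:=D_p\cA(x_0,p_0)$. Then $\dv(a\,\rmd f)=b+\dv F$, where
\[
F:=\cA(x_0,p_0)+a(\rmd f-p_0)-\cA(x,\rmd f)
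\]
satisfies $\|F\|\leq Cs^\beta$ on $B_s:=B_s(x_0)$. Write $[\,\cdot\,]_s$ for the root mean square over $B_s$. Let $k$ solve $\dv(a\,\rmd k)=0$ with $k-f\in W_0^{1,2}(B_s)$. The energy estimate gives $[\rmd f-\rmd k]_s\leq Cs^\beta$.

Let $P_s$ minimize $[\rmd f-P]_s$ among affine maps $P\colon\R^n\to\R^n$, and call the minimum $E(s)$. The components of $\rmd k-P_s$ solve the same constant coefficient equation as $k$. Their second derivatives are therefore bounded by $Cs^{-2}(E(s)+s^\beta)$ on $B_{s/2}$. For $\vartheta\leq1/2$ we obtain
\[
E(\vartheta s)\leq C\vartheta^2E(s)+C\vartheta^{-n/2}s^\beta .
\]
Fixing $\vartheta$ with $C\vartheta^2\leq\vartheta/2$ and iterating gives $E(s)\leq Cs^\beta$. Hence $\|P_s-P_{s/2}\|\leq Cs^\beta$ on $B_s$.

Summing over dyadic scales, we get $\|P_s(x_0)-p_0\|\leq Cs^\beta$. We also get $\|DP_s\|\leq Cs^{\beta-1}$ if $\beta<1$, and $\|DP_s\|\leq C(1+|\log s|)$ if $\beta=1$. Thus $[\rmd f-p_0]_s$ is at most $Cs^\beta$, respectively $Cs(1+|\log s|)$. Comparing two centers at distance $s/2$ shows that $\rmd f$ has this modulus of continuity. After finitely many repetitions, $\beta=1$.
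\end{proof}

\begin{lemma}[Interpolation between obstacles]\label{L:obst}
Let $u,w_1,w_2$ be Lipschitz on $B$. Suppose that, for $i=1,2$ and some $C_0>0$, we have $u\leq w_i$ and, weakly,
\[
\dv\cA(x,\rmd u)\geq-C_0,\qquad\dv\cA(x,\rmd w_i)\leq C_0 .
\]
Then there is $f\in C^1(B)$ with $u\leq f\leq\min\{w_1,w_2\}$ such that $\rmd f$ is locally log-Lipschitz.
\end{lemma}

\begin{proof}
We use the usual penalization behind the Lewy--Stampacchia inequality. Let $w:=\min\{w_1,w_2\}$ and
\[
b_\varepsilon(x,s):=C_0\min\{1,(s-w(x))_+/\varepsilon\}-C_0\min\{1,(u(x)-s)_+/\varepsilon\}.
\]
This function is nondecreasing in $s$, bounded by $C_0$, and zero at $s=u(x)$. Let $f_\varepsilon$ minimize the convex and coercive functional
\[
f\mapsto\int_B\Big[H(x,\rmd f)+\int_{u(x)}^{f(x)}b_\varepsilon(x,s)\dd s\Big]\dd x
\]
over $u+W^{1,2}_0(B)$. Comparison with $u$ bounds $f_\varepsilon$ in $W^{1,2}$. Moreover, $\dv\cA(x,\rmd f_\varepsilon)=b_\varepsilon(x,f_\varepsilon)$.

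The function $\zeta:=(f_\varepsilon-w_i-\varepsilon)_+$ lies in $W_0^{1,2}(B)$, and $b_\varepsilon(x,f_\varepsilon)=C_0$ wherever $\zeta>0$. Therefore
\[
\lambda\int\|\rmd\zeta\|^2\dd x\leq\int\big[\cA(x,\rmd f_\varepsilon)-\cA(x,\rmd w_i)\big]\cdot\rmd\zeta\dd x\leq0 .
\]
So $f_\varepsilon\leq w_i+\varepsilon$. Testing with $(u-\varepsilon-f_\varepsilon)_+$ likewise gives $f_\varepsilon\geq u-\varepsilon$. By Lemma \ref{L:reg}, a subsequence converges in $C^1_{\mathrm{loc}}$ to a function with the stated properties.
\end{proof}

\subsection{Absence of branching}
By Theorem \ref{T:BSC} and Lemma \ref{L:C}, the following statement contains Theorem \ref{T:NB}.

\begin{theorem}[Nonbranching from contraction]\label{T:NB2}
If $\CP(K,N)$ holds, then $(M,g)$ is timelike nonbranching.
\end{theorem}

\begin{proof}
Let $\gamma^1,\gamma^2\in G(I)$ agree on a maximal nondegenerate interval $[a,t_0]$. They have the same speed $L$. By time reversal, it suffices to exclude $t_0<1$. Assume $t_0<1$, and put $o:=\gamma^1_a$ and $z:=\gamma^1_{t_0}$. In a chart around $z$, define
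\[
u:=l_o,\qquad w_i:=(1-a)L-l(\cdot,\gamma^i_1).
\]
These functions are Lipschitz near $z$. By the reverse triangle inequality, $u\leq w_i$, with equality along $\gamma^i$. Lemma \ref{L:box} and its time reversal give, near $z$,
\begin{equation}\label{E:two}
\dv_\m\nabla u\leq C,\qquad\dv_\m\nabla w_i\geq-C .
\end{equation}

By Lemma \ref{L:geo}, $\rmd u$ and $\rmd w_i$ are unit covectors wherever they exist. We claim that they tend to $p_0:=g(\dot\gamma^1_{t_0},\cdot)/L$ as the base point tends to $z$. Indeed, $\nabla u(x)$ is the final unit tangent of a geodesic from $o$ to $x$. As $x\to z$, such geodesics subconverge in $C^1$ to a geodesic from $o$ to $z$. Its concatenation with $\gamma^1|_{[t_0,1]}$ is a maximizer, and so has no corner. This proves the claim for $u$. For $w_i$, concatenate with $\gamma^1|_{[a,t_0]}$ instead.

Write $\m=\omega\,\rmd x$, where $\omega$ is positive and Lipschitz, and set
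\[
H_0(x,p):=\omega(x)\Big[\tfrac14\big(g_x^{-1}(p,p)-1\big)^2-\tfrac12\,g_x^{-1}(p,p)\Big].
\]
At a unit covector $p$ with dual vector $p^\sharp$, we have
\[
D_pH_0=-\omega\,p^\sharp,\qquad D_p^2H_0=\omega\,(2\,p^\sharp\otimes p^\sharp-g^{-1}),
\]
and the last form is positive definite. Let $T$ be the second order Taylor polynomial of $H_0(z,\cdot)$ at $p_0$. Let $\chi\in C^\infty_c(\R^n)$ equal $1$ on the unit ball, and define
\[
H(x,p):=T(p)+\chi\big((p-p_0)/\delta\big)\,\big(H_0(x,p)-T(p)\big).
\]
Then $\|D_p^2(H-T)\|\leq C(\delta+\delta^{-2}\|x-z\|)$. We first choose $\delta$ small and then a small ball $B$ around $z$. This makes $H$ uniformly convex in $p$ over $B$, and it puts $\rmd u$ and $\rmd w_i$ within distance $\delta$ of $p_0$ a.e.~on $B$. Consequently, $\cA(x,\rmd u)=-\omega\nabla u$ and $\cA(x,\rmd w_i)=-\omega\nabla w_i$. By \eqref{E:two}, Lemma \ref{L:obst} applies and yields a function $f$.

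At a point $x=\gamma^i_t\in B$ we have $u(x)=f(x)=w_i(x)$. Since $f\geq u$, inequality \eqref{E:first} gives
\[
f(x+h)\geq f(x)+g(\dot\gamma^i_t,h)/L-C\|h\|^{3/2}.
\]
Hence $\dot\gamma^i_t=L\,\nabla f(\gamma^i_t)$ for $t$ near $t_0$ and $i=1,2$. The vector field $\nabla f=g^{-1}\rmd f$ is locally log-Lipschitz. By Osgood's uniqueness theorem, $\gamma^1=\gamma^2$ near $t_0$. This contradicts the maximality of $[a,t_0]$.
\end{proof}

\begin{remark}[Locality]
Every point of a Lipschitz spacetime has arbitrarily small globally hyperbolic neighborhoods \cite{SS}, and a maximizer remains maximizing in any open set containing it. So a distributional lower bound that holds only locally already excludes branching of timelike maximizers, without any causality assumption.
\end{remark}

\begin{example}[Maximality is essential]\label{E:pp}
Near the origin of $\R^4$, consider the $C^{1,1/2}$ metric
\[
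g=2\,\rmd u\,\rmd v+2P\,\rmd u^2-\rmd x^2-\rmd y^2,\qquad P:=3|y|^{3/2}-(x^2+y^2)^{3/4}.
\]
Then $\Ric_g=\Delta P\,\rmd u^2$, and $\Delta P=\frac94\big[|y|^{-1/2}-(x^2+y^2)^{-1/4}\big]\geq0$. Take $u=t$, $y=0$, $\dot v=\frac12-2P$, and $v(0)=0$. Both $x=0$ and $x=t_+^4/64$ then give unit timelike solutions of the geodesic equation. They agree precisely for $t\leq0$.
\end{example}

\section{From analytic to synthetic}\label{S:forward}

Once branching is excluded, the passage from $\TCDs_q$ to $\TCD_q$ follows known lines; see Cavalletti--Huesmann \cite{CH}, Cavalletti--Mondino \cite{CM}, and Braun \cite{Br}. We give the argument because our hypothesis is weaker than the ones stated there. By concavity of $s\mapsto s^q$, for $t\in(0,1)$ we have
\begin{equation}\label{E:conc}
l^q(x,y)\geq t^{1-q}\,l^q(x,z)+(1-t)^{1-q}\,l^q(z,y).
\end{equation}
If $x\ll y$, equality holds exactly when $z\in\ev_tG(\{(x,y)\})$.

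\begin{lemma}[Injectivity]\label{L:inj}
Assume $\CP(K,N)$, and let $S\subset I$ be cyclically monotone.
\begin{enumerate}
\item For $t\in(0,1)$, the map $\ev_t$ is injective on $G(S)$.
\item Outside an $\m$-null set, each point is the initial point of at most one element of $G(S)$. The same holds for final points.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose $\gamma_t=\sigma_t=z$. Apply \eqref{E:conc} to $(\gamma_0,\sigma_1)$ and to $(\sigma_0,\gamma_1)$, and add. Cyclical monotonicity forces equality in both. Hence $\gamma|_{[0,t]}$ followed by $\sigma|_{[t,1]}$ is a geodesic. By Theorem \ref{T:NB2}, it equals both $\gamma$ and $\sigma$.

(ii) We first show that $\m$-a.e.~$x$ has at most one partner $y$ with $(x,y)\in S$. By a countable covering, we may assume $S\subset Y_0\times Y_1\subset I$ with $Y_0,Y_1$ compact. The cost is continuous on this product. Rockafellar's construction \cite[proof of Thm.~5.10]{Vi} thus gives a continuous $\psi$ on $Y_1$ such that $S$ lies in
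\[
\hat S:=\{(x,y)\in Y_0\times Y_1:\ y\text{ maximizes }l^q(x,\cdot)-\psi\text{ over }Y_1\}.
\]
This set is compact and cyclically monotone. If the claim fails, there are disjoint compact sets $D_1,D_2\subset Y_1$ and a compact set $A$ with $\m[A]>0$ whose points all have $\hat S$-partners in both $D_1$ and $D_2$. Put $S_i:=\hat S\cap(A\times D_i)$.

Fix $i$, and enumerate a countable dense subset of $D_i$ as $y_1,y_2,\dots$. Let $S^k$ consist of the pairs $(x,y_j)\in A\times\{y_1,\dots,y_k\}$ for which $y_j$ maximizes $l^q(x,\cdot)-\psi$ among $y_1,\dots,y_k$. This set is compact and cyclically monotone, and it projects onto $A$. By (i), elements of $G(S^k)$ with different endpoints $y_j$ do not meet at time $t$. Summing the time reversal of \eqref{E:C} over $j$ gives $\m[\ev_tG(S^k)]\geq(1-Ct)\,\m[A]$.

As $k\to\infty$, all limit points of $S^k$ lie in $S_i$. Hence every neighborhood of the compact set $\ev_tG(S_i)$ eventually contains $\ev_tG(S^k)$, and
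\[
\m[\ev_tG(S_i)]\geq(1-Ct)\,\m[A].
\]
By (i), the sets $\ev_tG(S_1)$ and $\ev_tG(S_2)$ are disjoint. Both lie in the $Ct$-neighborhood of $A$, whose measure tends to $\m[A]$ as $t\to0$. This is a contradiction.

By \eqref{E:conc}, the set $(\ev_0,\ev_{1/2})G(S)$ is also cyclically monotone. By what we just showed, $\m$-a.e.~initial point determines the midpoint. By (i), it determines the geodesic. Time reversal gives the claim for final points.
\end{proof}

\begin{theorem}[Uniqueness and pathwise inequality]\label{T:path}
Assume $\TCDs_q(K,N)$, and let $\mu_i=\rho_i\m$ be a timelike $q$-dualizable pair. Then there is exactly one optimal dynamical coupling $\bpi$ of $\mu_0$ and $\mu_1$, and it is induced by a map from $\mu_0$. Each measure $(\ev_t)_\sharp\bpi$ has a density $\rho_t$ with respect to $\m$. For every $t\in(0,1)$ and $N'\geq N$, $\bpi$-a.e.~$\gamma$ satisfies
\begin{equation}\label{E:path}
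\rho_t(\gamma_t)^{-1/N'}\geq\tau^{(1-t)}_{K,N'}(|\dot\gamma|)\,\rho_0(\gamma_0)^{-1/N'}+\tau^{(t)}_{K,N'}(|\dot\gamma|)\,\rho_1(\gamma_1)^{-1/N'}.
\end{equation}
In particular, $\TCD_q(K,N)$ holds.
\end{theorem}

\begin{proof}
Existence follows by measurable selection of geodesics. Any optimal dynamical coupling $\bpi$ is concentrated on $G(S)$ for some cyclically monotone $S\subset I$. By Lemmas \ref{L:C} and \ref{L:inj}, it is concentrated on a Borel set $G$ on which every $\ev_t$, $t\in[0,1]$, is injective. In particular, it is induced by a map. Applying this to the average of two optimal dynamical couplings proves uniqueness.

Every set of positive $\bpi$-measure contains a compact set $E\subset G$ with $\bpi[E]>0$ and $\ev_0(E)\times\ev_1(E)\subset I$. The normalized restriction $\bpi_E$ of $\bpi$ to $E$ is an optimal dynamical coupling of a separated, absolutely continuous pair. By uniqueness, it is the coupling in \eqref{E:TCD} for that pair, and it represents the $q$-geodesic there. By injectivity, $(\ev_t)_\sharp\bpi_E$ is the normalized restriction of $(\ev_t)_\sharp\bpi$ to $\ev_t(E)$.

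If $(\ev_t)_\sharp\bpi$ had a singular part, we could choose $E$ so that $(\ev_t)_\sharp\bpi_E$ is singular. Its entropy would vanish, contrary to \eqref{E:TCD}. So $\rho_t$ exists. Now \eqref{E:TCD} for $\bpi_E$ is exactly \eqref{E:path} integrated over $E$. Since $E$ can be chosen inside any set of positive measure, \eqref{E:path} holds a.e. Integrating it against $\bpi$ gives $\TCD_q(K,N)$.
\end{proof}

\section{From synthetic to analytic}\label{S:converse}

\subsection{A criterion for timelike dualizability}
We will apply \eqref{E:path} to measures with overlapping supports. For this we need the following variant of results of Kell--Suhr \cite[Thms.~2.8, 2.12]{KS}. It involves no curvature assumption.

\begin{lemma}[Chronological optimal couplings]\label{L:chron}
Suppose that $\spt\mu_0$ is connected, that $\mu_1\ll\m$, and that some coupling $\bar\pi$ of $\mu_0$ and $\mu_1$ has support in $I$. Then every optimal coupling $\pi$ is concentrated on $I$.
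\end{lemma}

\begin{proof}
Let $S\subset J\cap(\spt\mu_0\times\spt\mu_1)$ be a $\sigma$-compact cyclically monotone set carrying $\pi$. Fix $(x_0,y_0)\in S$, and define
\[
\psi(y):=\sup\sum_{i=0}^k\big[l^q(x_i,y_{i+1})-l^q(x_i,y_i)\big]\in[-\infty,\infty].
\]
The supremum runs over $k\geq0$ and $(x_1,y_1),\dots,(x_k,y_k)\in S$, with $y_{k+1}:=y$. Then $\psi(y_0)=0$, the function $\psi$ is nondecreasing along causal curves, and
\begin{equation}\label{E:psi}
\psi(y')\geq\psi(y)+l^q(x,y')-l^q(x,y)\quad\text{if }(x,y)\in S\text{ and }x\leq y'.
\end{equation}

Let $E$ be either $\{\psi>-\infty\}$ or $\{\psi=\infty\}$. Let $A$ be the set of points with an $S$-partner in $E$. By \eqref{E:psi}, $I^+(A)\subset E$, and hence $\mu_1[I^+(A)]\leq\mu_0[\cl A]$. Choose $\delta>0$ such that $x'\ll y$ whenever $(x,y)\in\spt\bar\pi$ and $x'$ is within $r$-distance $\delta$ of $x$. The open $\delta$-neighborhood $A^\delta$ of $A$ then satisfies
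\[
\mu_0[A^\delta]\leq\mu_1[I^+(A)]\leq\mu_0[\cl A].
\]
Thus $\cl A$ is open and closed in $\spt\mu_0$. So either $A$ is empty, or $A$ is dense in $\spt\mu_0$ and $\spt\mu_1\subset I^+(A)\subset E$. Since $\psi(y_0)=0$, the second alternative holds for $\{\psi>-\infty\}$ and the first for $\{\psi=\infty\}$. Hence $\psi(y)$ is finite for all $(x,y)\in S$.

Let $Y$ be the projection of $S\setminus I$ to the second factor; it is $\sigma$-compact. Let $\Phi$ be the local flow of a smooth timelike vector field. For $y\in Y$ and small $\varepsilon>0$, \eqref{E:psi} and the reverse triangle inequality give
\[
\psi(\Phi_\varepsilon y)-\psi(y)\geq l^q(y,\Phi_\varepsilon y)\geq c\,\varepsilon^q
\]
with $c>0$. A monotone function of one variable is differentiable at a.e.~point where it is finite. So $Y$ meets each flow line in a null set. By Fubini's theorem, $\m[Y]=0$, and therefore $\pi[S\setminus I]\leq\mu_1[Y]=0$.
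\end{proof}

\subsection{A Bochner inequality}

\begin{proposition}[Distributional Bochner inequality]\label{P:Boch}
Assume $\TCDs_q(K,N)$. Let $\phi$ be smooth with timelike gradient on an open set. Put $X:=|\nabla\phi|^{q'-2}\nabla\phi$ and $\theta:=\dv_\m X$. Then, as distributions on that set,
\begin{equation}\label{E:BI}
\Ric_\m(X,X)\geq K|X|^2+\frac{\theta^2}N-\tr(\nabla X)^2 .
\end{equation}
\end{proposition}

\begin{proof}
The claim is local. Fix a coordinate ball $\Omega$ with compact closure in the domain of $\phi$. By strong causality, there is a smaller concentric ball $B$ such that all causal curves with endpoints near $\cl B$ stay in $\Omega$. Let $\eta\in C_c^\infty(B)$ be nonnegative. Rescaling $\m$, we may assume $\m[B]=1$. Let $\mu$ be the restriction of $\m$ to $B$.

Let $\Phi$ be the flow of the Lipschitz vector field $X$. For small $s>0$, put $\mu_\pm:=(\Phi_{\pm s})_\sharp\mu$. By Liouville's formula, the density of $\mu_\pm$ at $\Phi_{\pm s}(x)$ is $\mathrm e^{-j_\pm(x)}$ for a.e.~$x\in B$, where
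\[
j_\pm(x):=\int_0^{\pm s}\theta(\Phi_tx)\dd t=O(s).
\]
The coupling $(\Phi_{-s},\Phi_s)_\sharp\mu$ has support in $I$. By Lemma \ref{L:chron}, Theorem \ref{T:path} applies to $(\mu_-,\mu_+)$.

We parametrize the resulting geodesics on $[-s,s]$, so that $\gamma_0$ is now the midpoint. We write $\E$ for integration against their law. By \eqref{E:path}, the densities of the laws of $\gamma_t$ are bounded uniformly in $s$ and $t$. The points $x^\pm:=\Phi_{\mp s}(\gamma_{\pm s})$ both have law $\mu$.

\smallskip
\emph{Step 1: the geodesics follow $X$.} Put $k:=|\nabla\phi|^{q'}/q'$. For causal $w\in T_xM$, let
\[
D(x,w):=\rmd\phi(w)-\frac{|w|^q}q-k(x).
\]
This function is convex in $w$. At $w=X(x)$ it vanishes together with its $w$-gradient, and its $w$-Hessian is positive definite. Therefore $D(x,w)\geq c\min\{\|w-X(x)\|,\|w-X(x)\|^2\}$ for $x\in\Omega$, with $c>0$.

Let $\bar\gamma_t:=\Phi_t(x^-)$. Then $\bar\gamma_{-s}=\gamma_{-s}$, the point $\bar\gamma_s$ has law $\mu_+$, and $D(\bar\gamma,\dot{\bar\gamma})=0$. Every causal curve $\sigma$ on $[-s,s]$ obeys $\int|\dot\sigma|^q\dd t\leq(2s)^{1-q}l^q(\sigma_{-s},\sigma_s)$, with equality for geodesics. So optimality gives $\E\int|\dot\gamma|^q\dd t\geq\E\int|\dot{\bar\gamma}|^q\dd t$. The terms containing $\rmd\phi$ depend only on the marginals, and we obtain
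\begin{equation}\label{E:def}
\E\int_{-s}^sD(\gamma_t,\dot\gamma_t)\dd t\leq\E\int_{-s}^s\big[k(\bar\gamma_t)-k(\gamma_t)\big]\dd t .
\end{equation}

Put $e_t:=\|\dot\gamma_t-X(\gamma_t)\|$, and write $\langle\cdot\rangle$ for the average over $\gamma$ and $t\in[-s,s]$. Lemma \ref{L:geo} gives $e_t\leq C/s$, and Gronwall's lemma gives $\|\gamma_t-\bar\gamma_t\|\leq C\int_{-s}^se$. Since $k$ is Lipschitz, \eqref{E:def} shows that $m:=\langle\min\{e,e^2\}\rangle$ satisfies
\[
m\leq Cs\langle e\rangle\leq Cs(m+\sqrt m).
\]
Thus $m\leq Cs^2$ for small $s$. Since also $\langle e^2\rangle\leq Cm/s$, it follows that
\begin{equation}\label{E:close}
\langle e+e^2\rangle\leq Cs,\qquad\E\sup_t\|\gamma_t-\bar\gamma_t\|\leq Cs^2,\qquad\E\|\gamma_0-x^\pm\|\leq Cs^2 .
\end{equation}

Let $F$ be a bounded Borel function. Approximate $F$ in $L^1$ by Lipschitz functions and use the uniform density bounds. This gives
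\begin{equation}\label{E:F}
\sup_{|t|\leq s}\E\big[|F(\gamma_t)-F(x^-)|+|F(\Phi_tx^\pm)-F(x^-)|\big]\to0\quad\text{as }s\to0 .
\end{equation}

\emph{Step 2: the law of the midpoint.} By the density bounds and Fubini's theorem, almost every $\gamma$ meets the set where $g$ is not differentiable only at a null set of times. By Lemma \ref{L:geo}, $(\eta\circ\gamma)''=\Hess\eta(\dot\gamma,\dot\gamma)$ a.e. Along almost every flow line of $X$, the second derivative of $\eta$ is $\Hess\eta(X,X)+\rmd\eta(\nabla_XX)$.

We apply the identity $f(s)+f(-s)-2f(0)=\int_{-s}^s(s-|t|)f''(t)\dd t$ to $\eta\circ\gamma$ and to $\eta\circ\bar\gamma$. The endpoints of these two curves have the same laws. By \eqref{E:close} and \eqref{E:F}, the Hessian terms cancel up to $o(s^2)$. This leaves
\begin{equation}\label{E:mid}
\E\,\eta(\gamma_0)=\int\eta\dd\m+\frac{s^2}2\int\rmd\eta(\nabla_XX)\dd\m+o(s^2).
\end{equation}

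\emph{Step 3: the density at the midpoint.} Let $\rho$ be the density of the law of $\gamma_0$, and abbreviate $j^\pm:=j_\pm(x^\pm)$. By \eqref{E:path},
\[
\rho(\gamma_0)^{-1/N}\geq2\tau^{(1/2)}_{K,N}(2s|\dot\gamma|)\,\exp\Big(\frac{j^++j^-}{2N}\Big)\cosh\Big(\frac{j^+-j^-}{2N}\Big).
\]
The inequalities $-\log\cos a\geq a^2/2$ and $\log\cosh a\leq a^2/2$ show that $N\log(2\tau^{(1/2)}_{K,N}(L))\geq KL^2/8$ for all $L$. Using $1/\rho\geq1-\log\rho$, we find
\begin{equation}\label{E:rho}
\frac1{\rho(\gamma_0)}\geq1+\frac{j^++j^-}2+\frac{(j^+-j^-)^2}{8N}+\frac{Ks^2}2|\dot\gamma|^2-Cs^4 .
\end{equation}
Multiply by $\eta(\gamma_0)$ and take expectations. The left-hand side is at most $\int\eta\dd\m$.

By \eqref{E:close} and \eqref{E:F}, the quantities $j^\pm/s\mp\theta(x^-)$ are bounded and tend to zero in mean. Also $|\dot\gamma|^2-|X|^2(x^-)$ tends to zero in mean. So the third and fourth terms in \eqref{E:rho} contribute
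\[
\frac{s^2}2\int\eta\,\Big[\frac{\theta^2}N+K|X|^2\Big]\dd\m+o(s^2).
\]
For the second term, \eqref{E:close} gives $\E[\eta(\gamma_0)j^\pm]=\int\eta\,j_\pm\dd\m+O(s^3)$. Changing variables with Liouville's formula yields
\[
\int\eta\,(\theta\circ\Phi_t)\dd\m=\int\eta\,\theta\dd\m-t\int\theta\,(X\eta+\theta\eta)\dd\m+o(t).
\]
Hence the second term contributes $-\frac{s^2}2\int\theta\,(X\eta+\theta\eta)\dd\m+o(s^2)$.

We insert \eqref{E:mid} for the first term, divide by $s^2/2$, and let $s\to0$. The result is
\[
\int\big[\theta\,(X\eta+\theta\eta)-\rmd\eta(\nabla_XX)\big]\dd\m\geq\int\eta\,\Big[\frac{\theta^2}N+K|X|^2\Big]\dd\m .
\]
By \eqref{E:Boch}, this is \eqref{E:BI}.
\end{proof}

\begin{theorem}[Distributional bound from $\TCD$]\label{T:conv}
If $\TCDs_q(K,N)$ holds for some $q\in(0,1)$, then $\Ric_{g,\m,N}\geq K$ timelike distributionally.
\end{theorem}

\begin{proof}
Work in a chart. Apply \eqref{E:BI} to linear $\phi$, and divide by the positive Lipschitz function $|\nabla\phi|^{2q'-4}$. This shows that $\Ric_\m(g^{-1}p,g^{-1}p)$ is locally bounded from below for an open cone of constant covectors $p$. It is therefore a signed Radon measure. By polarization, so are all components of $\Ric_\m$. Mollification shows that their pairing with Lipschitz densities is integration. Write $\Ric_\m=R\,\m+R'\nu$, where $\nu\geq0$ is singular with respect to $\m$, and $R,R'$ are fields of symmetric bilinear forms.

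Now apply \eqref{E:BI} to the countably many quadratic polynomials with rational coefficients, each on the open set where its gradient is timelike. At every point, their $2$-jets are dense. It follows that $R'_x(v,v)\geq0$ for $\nu$-a.e.~$x$ and all timelike $v$. It also follows that, for $\m$-a.e.~$x$, inequality \eqref{E:BI} holds at $x$ with $R_x$ in place of $\Ric_\m$, for every $2$-jet with timelike gradient.

Let $x$ be such a point, at which $g$ and $V$ are differentiable. There, $\nabla X=\mathcal H\circ\Hess\phi$, where
\[
\mathcal H:=|\nabla\phi|^{q'-2}g^{-1}+(q'-2)|\nabla\phi|^{q'-4}\,\nabla\phi\otimes\nabla\phi
\]
is symmetric and negative definite. Given a timelike $v$ and $\lambda\in\R$, we can thus choose the jet so that $X=v$ and $\Hess\phi=\lambda\mathcal H^{-1}$. Then $\nabla X=\lambda\,\mathrm{Id}$, and
\[
R_x(v,v)\geq K|v|^2+\frac{(n\lambda-\rmd V(v))^2}N-n\lambda^2 .
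\]
If $N>n$, the choice $\lambda=-\rmd V(v)/(N-n)$ gives $R_x(v,v)\geq K|v|^2+\rmd V(v)^2/(N-n)$. If $N=n$, the right-hand side is affine in $\lambda$, which forces $\rmd V(v)=0$. Then $V$ is constant and $R_x(v,v)\geq K|v|^2$. Together with the sign of $R'$, this proves the theorem.
\end{proof}

\subsection{Measure contraction with the exact dimension}
For smooth spacetimes, the next result is due to Cavalletti--Mondino \cite[App.~A]{CM}. We expand the d'Alembert comparison inequality at short distances, after averaging over its base point.

\begin{theorem}[Distributional bound from contraction]\label{T:convC}
If $\m=\vol_g$ and $\CP^-(K,n)$ holds, then $\Ric_g\geq K$ timelike distributionally.
\end{theorem}

\begin{proof}
Fix a chart, a point $z$ in it, and a timelike vector $v_0$ at $z$. Choose small balls $B\ni z$ and $B'\ni v_0$ such that every $v\in\cl B'$ is timelike on a neighborhood of $\cl B$. Let $\eta\in C^\infty_c(B)$ and $\psi\in C_c^\infty(B')$ be nonnegative. Let $g_\varepsilon$ be the coordinate mollifications of $g$, with their local time separations near $z$.

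\smallskip
\emph{Step 1: expansion of $l^2$.} We claim that, in $L^1(B\times B')$ as $s\to0$,
\begin{equation}\label{E:exp}
s^{-2}\,l(x,x+sv)^2=\int_0^1g_{x+tsv}(v,v)\dd t+s^2\,Q(g(x),\partial g(x),v)+o(s^2).
\end{equation}
Here $Q$ is a continuous function, which is the same for $g$ and for all $g_\varepsilon$ with small $\varepsilon$.

Put $x_t:=x+tsv$ and $F(x,v):=\sqrt{g_x(v,v)}$. By strong causality, a geodesic from $x$ to $x+sv$ stays near $z$. There the Euclidean norm of causal vectors is bounded by a multiple of $g_z(v_0,\cdot)$, so the geodesic has Euclidean length $O(s)$. By Lemma \ref{L:geo}, it has the form $x_t+s^2\xi_t$ with
\[
\xi\in\Xi:=\{\xi\in C^1([0,1];\R^n):\xi_0=\xi_1=0,\ \|\dot\xi\|\leq C_1\}.
\]
The constant $C_1$ depends only on bounds which $g$ shares with the $g_\varepsilon$. For small $s$, all curves of this form are timelike. Their length divided by $s$ equals
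\begin{equation}\label{E:len}
\int_0^1F(x_t,v)\dd t+s^2\int_0^1\Big[F_x\,\xi+t\,F_{xv}(v,\dot\xi)+\tfrac12F_{vv}(\dot\xi,\dot\xi)\Big]\dd t+o(s^2),
\end{equation}
with derivatives evaluated at $(x,v)$. The term of order $s$ vanishes because $\int\dot\xi\dd t=0$.

After taking the supremum over $\Xi$ and dividing by $s^2$, the error in \eqref{E:len} is bounded and tends to zero in $L^1(B\times B')$. To see this, note first that $F_v(x_t,v)=F_v(x,v)+st\,F_{xv}v+o(s)$ for a.e.~$x$. Next, by Rademacher's theorem, the bounded function
\[
y\mapsto s^{-2}\sup_{\|h\|\leq C_1s^2}\|g(y+h)-g(y)-\partial g(y)h\|
\]
tends to zero a.e. It therefore tends to zero in $L^1$, also after the translation $y=x_t$. Finally, $\partial g(x_t)\to\partial g(x)$ in $L^1$.

The supremum over $\Xi$ of the second integral in \eqref{E:len} is a continuous function $Q_0$ of $(g(x),\partial g(x),v)$. Moreover, for a.e.~$x$,
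\[
\Big[\int_0^1F(x_t,v)\dd t\Big]^2=\int_0^1F(x_t,v)^2\dd t-\frac{s^2}{12}(F_xv)^2+o(s^2),
\]
with a remainder that is uniformly $O(s^2)$. So \eqref{E:exp} holds with $Q:=2FQ_0-(F_xv)^2/12$.

\smallskip
\emph{Step 2: averaged comparison.} Put $\omega:=\sqrt{|\det g|}$ and $a^{ij}:=\omega g^{ij}$. Apply \eqref{E:box} with $o=x$ and $\phi(y):=\psi((y-x)/s)$. Integrate by parts, substitute $y=x+sv$, and integrate against $\eta(x)\dd x$. In view of \eqref{E:Theta}, we get
\begin{equation}\label{E:Sg}
S_g(s)\leq-\frac K3s^2\iint\eta(x)\,\psi(v)\,g_x(v,v)\,\omega(x)\dd v\dd x+o(s^2).
\end{equation}
Here, with $a^{ij}$, $\partial_ia^{ij}$, and $\omega$ evaluated at $x+sv$,
\[
S_g(s):=\iint\eta(x)\Big[\frac{l(x,x+sv)^2}{2s^2}\big(a^{ij}\,\partial_i\partial_j\psi+s\,\partial_ia^{ij}\,\partial_j\psi\big)-n\,\omega\,\psi\Big]\dd v\dd x .
\]

Insert \eqref{E:exp}. Apart from the term containing $Q$ and the remainder, $S_g(s)$ is an average over $t$ and $v$ of correlations
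\[
\int\eta(x)\,\alpha(x+h)\,\beta(x+k)\dd x\quad\text{at }(h,k)=(tsv,sv).
\]
In each of them $\alpha$ is Lipschitz. Either $\beta$ is Lipschitz too, or $\beta=\partial_ia^{ij}$ is bounded and the term carries an extra factor $s$.

Translating $x$ by $-k$ shows that such a correlation is $C^1$ in $(h,k)$. Its derivatives are sums of correlations in which $\eta$ or $\alpha$ is differentiated once. If $\beta$ is Lipschitz, we repeat this with the roles of $\alpha$ and $\beta$ exchanged, and the correlation is $C^2$. Consequently,
\[
S_g(s)=c_0(g)+c_1(g)\,s+c_2(g)\,s^2+o(s^2),
\]
where each $c_i(g)$ is the integral of a continuous function of $x$, $v$, $g(x)$, and $\partial g(x)$. The same formulas hold for $g_\varepsilon$. By dominated convergence, $c_i(g_\varepsilon)\to c_i(g)$.

For a smooth metric, the expansion of the volume element in normal coordinates gives
\[
\dv\nabla(l_x^2/2)(x+sv)=n-\frac{s^2}3\Ric_x(v,v)+O(s^3).
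\]
This determines $c_i(g_\varepsilon)$. Letting $\varepsilon\to0$, we obtain $c_0(g)=c_1(g)=0$ and
\[
c_2(g)=-\frac13\int\psi(v)\,\langle\Ric_g(v,v),\eta\,\vol_g\rangle\dd v .
\]

Since $\eta$ and $\psi$ are arbitrary, \eqref{E:Sg} shows that $\Ric_g(v,v)\geq K\,g(v,v)$ for every constant vector $v$, on the open set where $v$ is timelike. By polarization, $\Ric_g-Kg=R\,\nu$ for a Radon measure $\nu\geq0$ and a field $R$ of symmetric bilinear forms. For $\nu$-a.e.~$x$, we have $R_x(v,v)\geq0$ for all rational timelike $v$, hence for all timelike $v$. This is the claim.
\end{proof}

\section{Proofs of the equivalence and its application}\label{S:end}

\begin{proof}[Proof of Theorem \ref{T:main}]
Theorems \ref{T:BSC} and \ref{T:path} show that (i) implies (iii), which trivially implies (ii). Separated pairs are timelike $q$-dualizable, so (ii) implies $\TCDs_q(K,N)$. This implies (i) by Theorem \ref{T:conv}. Next, (i) implies (iv) by Theorem \ref{T:BSC}. If $\m=\vol_g$ and $N=n$, then (iv) implies (i) by Lemma \ref{L:C} and Theorem \ref{T:convC}.
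\end{proof}

\begin{proof}[Proof of Corollary \ref{C:stab}]
Under these hypotheses, the positive parts of the time separations $l_j$ of $g_j$ converge locally uniformly to $l_+$ \cite[\S2]{MRS}. Let $A\subset I^+(o)$ be compact with positive volume, and let $t\in(0,1)$. For large $j$, the set $A$ lies in the $g_j$-chronological future of $o$. By Theorem \ref{T:BSC} and Lemma \ref{L:C}, inequality \eqref{E:C} holds for $(M,g_j,\vol_{g_j})$ with $N=n$. Let $Z_j$ be the set on its left-hand side.

By uniform global hyperbolicity, the sets $Z_j$ lie in a common compact set. Each limit point $z$ of points $z_j\in Z_j$ satisfies $l(o,z)=t\,l(o,y)$ and $l(z,y)=(1-t)\,l(o,y)$ for some $y\in A$. So $z$ belongs to the compact set $Z:=\ev_tG(\{o\}\times A)$. The densities $\rmd\vol_{g_j}/\rmd\vol_g$ tend to $1$ locally uniformly, and hence $\vol_g[Z]\geq\limsup_j\vol_{g_j}[Z_j]$. Thus $(M,g,\vol_g)$ satisfies $\CP^-(K,n)$, and Theorem \ref{T:convC} applies.
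\end{proof}

\end{document}
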